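\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tX}{\widetilde{X}}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title{Nonnegative Hermitian Forms and Hermitian Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the irreducible real algebraic subsets of complex projective space on which every nonnegative Hermitian form is a sum of Hermitian squares. The multidegrees of the complexification of any such subset satisfy an inequality, and nonnegative forms are sums of Hermitian squares exactly when equality holds. This one criterion contains the Fej\'er--Riesz theorem, the complex S-lemma, Hilbert's theorem of 1888 and its extension to real varieties of minimal degree. Dually, it characterizes the Hermitian spectrahedral cones that are generated by an irreducible variety of rank one matrices. As an application we find, for every $d$, all finite subsets of $\ZZ^d$ from which positive semidefinite functions can be extended.
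\end{abstract}

\maketitle

\section{Introduction}

A Hermitian form $f(z)=\sum a_{ij}z_i\bar z_j$ has a well defined sign at each point of complex projective space. It is visibly nonnegative on a subset $Z$ if it agrees there with a \textit{sum of Hermitian squares} $|\ell_1(z)|^2+\dots+|\ell_r(z)|^2$, where the $\ell_i$ are complex linear forms. For which sets $Z$ does every nonnegative Hermitian form have such a certificate? These are the sets on which the complex semidefinite relaxation is exact for every objective. They are also the sets on which every positive semidefinite moment matrix has a representing measure.

The oldest example is the Fej\'er--Riesz theorem, where $Z$ is the curve $(1,\zeta,\dots,\zeta^d)$, $|\zeta|=1$. Calder\'on and Pepinsky \cite{CP} and Rudin \cite{Rudin} found that its analogue in two variables fails. Gabardo \cite{Gab} studied arbitrary finite sets of frequencies, and Bakonyi and N{\ae}vdal \cite{BN} classified the planar sets for which the theorem survives. Further examples come from other subjects. The complex S-lemma concerns sets defined by two Hermitian equations \cite{FY}. Woronowicz's theorem on positive maps \cite{Wor} gives the example $\RR\PP^2\times\CC\PP^1$, and Hildebrand \cite{Hil22} obtained another from cubic polynomials on the two-dimensional sphere.

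For subsets of \textit{real} projective space the question is understood. Hilbert settled it for Veronese varieties. Blekherman \cite{Ble} explained the smallest failures through the extreme rays of the dual cone. Blekherman, Smith and Velasco \cite{BSV} then proved that nonnegative quadratic forms on an irreducible variety with dense real points are all sums of squares if and only if the variety has minimal degree. Reducible varieties were treated in \cite{BSiV}, which also solved the problem, studied by Hildebrand \cite{Hil16}, of describing the real spectrahedral cones generated by rank one matrices.

Separating real and imaginary parts does not reduce the Hermitian question to the real one. Two Hermitian equations, for instance, become two real quadrics, and their intersection does not have minimal degree. To our knowledge no general criterion was known in the Hermitian case. We give one for all irreducible real varieties, of any dimension and with any singularities. Reducible varieties are not treated here.

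\subsection{Main Results}
Let $\PP=\CC\PP^{n-1}$ and let $Z\subseteq \PP$ be a subset that lies in no hyperplane. The \textit{complexification} of $Z$ is the Zariski closure
$$X=\overline{\{(z,\bar z) \mid z\in Z\}}\subseteq \PP\times\PP .$$
We call $Z$ an \textit{irreducible real variety} if $X$ is irreducible and $Z=\{z \mid (z,\bar z)\in X\}$. Let $m=\dim X$, which is the real dimension of $Z$.

For $0\le j\le m$ the \textit{multidegree} $\delta_j$ is the number of points $(z,w)\in X$ that satisfy $m-j$ general linear equations in $z$ and $j$ general linear equations in $w$. We set
$$\delta=\max_j\delta_j, \qquad k=\min\{j \mid \delta_j=\delta\}.$$

\begin{theorem}\label{main}
Let $Z\subseteq\CC\PP^{n-1}$ be an irreducible real variety of dimension $m$ that lies in no hyperplane. Then
\begin{equation}\label{ineq}
\delta\ \ge\ n-m+k .
\end{equation}
Equality holds if and only if every Hermitian form that is nonnegative on $Z$ agrees on $Z$ with a sum of Hermitian squares.
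\end{theorem}

We call $Z$ and $X$ \textit{minimal} when equality holds in \eqref{ineq}. If $Z\subseteq\RR\PP^{n-1}$, then all multidegrees equal the ordinary degree, so $k=0$ and we recover the theorem of \cite{BSV}. In general the term $k$ is essential. There are surfaces in $\CC\PP^4$ with multidegrees $(3,4,3)$, and they are minimal. Real quartic del Pezzo surfaces have the same $n$, $m$ and $\delta$, but their multidegrees are $(4,4,4)$ and they are not minimal.

Here is the dual statement.

\begin{theorem}\label{dual}
Let $L$ be a real vector space of Hermitian matrices that contains a positive definite matrix. Suppose that $Z=\{z\in\PP \mid zz^*\in L\}$ is an irreducible real variety. Then all extreme rays of the cone of positive semidefinite matrices in $L$ have rank one if and only if $L$ is spanned by its rank one elements and $Z$ is minimal.
\end{theorem}

Minimality restricts $Z$ severely:

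\begin{cor}\label{shape}
Suppose that $Z$ is minimal. Then for $j\le k$ the multidegree $\delta_j$ is either $0$ or $n-m+j$. Furthermore, the smallest complex subvariety of $\PP$ containing $Z$ has minimal degree.
\end{cor}

These results are proved in Section \ref{proofs}. The idea is to pass from the dual cone to the face through a general boundary point. This cuts $X$ by a pair of hyperplanes, and the multidegrees control what happens to the equations of $X$. For a minimal variety, $k$ such cuts lead to a variety of minimal degree in the classical sense.

A finite set $\Lambda\subset\ZZ^d$ has the \textit{extension property} if every nonnegative trigonometric polynomial with frequencies in $\Lambda-\Lambda$ is a sum of terms $|q|^2$, where $q$ has frequencies in $\Lambda$. Equivalently, every function $c$ on $\Lambda-\Lambda$ with a positive semidefinite matrix $(c(\lambda-\mu))_{\lambda,\mu\in\Lambda}$ extends to a positive semidefinite function on $\ZZ^d$. There is no loss in assuming that $\Lambda-\Lambda$ generates $\ZZ^d$. In Section \ref{trig} we prove:

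\begin{cor}\label{FR}
Suppose that $\Lambda-\Lambda$ generates $\ZZ^d$, $d\geq1$. Then $\Lambda$ has the extension property if and only if, up to an affine automorphism of $\ZZ^d$, one of the following holds:
\begin{enumerate}
\item $d=1$ and $\Lambda=\{0,\dots,a\}$;
\item $d=2$ and $\Lambda=(\{0\}\times\{0,\dots,a\})\cup(\{1\}\times\{0,\dots,b\})$ with $|a-b|\le1$.
\end{enumerate}
In particular, no finite set of dimension three or more has the extension property.
\end{cor}

The planar case is the theorem of \cite{BN}. In Section \ref{examples} we go through the other known examples and obtain an S-lemma with a parameter:

\begin{cor}\label{Slemma}
Let $J$ be a nonsingular indefinite Hermitian $r\times r$ matrix and let $d\ge1$. The following statement holds if and only if $r=2$ or $(r,d)=(3,1)$. Whenever a Hermitian matrix polynomial $A(t)$ of degree at most $2d$ satisfies $v^*A(t)v\ge0$ for all $t\in\RR$ and all $v$ with $v^*Jv=0$, there is a real polynomial $\lambda$ of degree at most $2d$ such that $A(t)-\lambda(t)J$ is positive semidefinite for all $t\in\RR$.
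\end{cor}

\section{Dual Cones}

Let $X\subseteq\PP\times\PP$ be a Zariski closed set. We write $L(X)$ for the complex span of the matrices $zw^T=z\otimes w$ with $(z,w)\in X$. Its dual is the space of bilinear forms restricted to $X$. We call $X$ \textit{nondegenerate} if neither of its projections lies in a hyperplane. We call $X$ \textit{real} if it is invariant under $(z,w)\mapsto(\bar w,\bar z)$. In that case $L(X)$ is closed under taking adjoints, so it is spanned by its Hermitian elements.

For real $X$ we consider two closed pointed convex cones $C(X)\subseteq K(X)$:
$$C(X)=\operatorname{cone}\{zz^* \mid (z,\bar z)\in X\},\qquad K(X)=\{\sigma\in L(X) \mid \sigma \text{ is positive semidefinite}\}.$$
We call $X$ \textit{exact} if $K(X)$ contains a positive definite matrix and $K(X)=C(X)$. We do not assume that the points $(z,\bar z)$ are dense in $X$. When these notions are applied to a section $X\cap(\PP R\times\PP R')$, the ambient spaces are $R$ and $R'$.

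\begin{lemma}\label{duality}
Let $Z$ and $X$ be as in Theorem \ref{main}. Every Hermitian form nonnegative on $Z$ agrees on $Z$ with a sum of Hermitian squares if and only if $X$ is exact.
\end{lemma}
\begin{proof}
Under the trace pairing, $C(X)$ is dual to the cone of forms nonnegative on $Z$. The cone $K(X)$ is dual to the sum of the positive semidefinite cone and the space of forms vanishing on $Z$. Since $Z$ spans $\PP$, these two summands meet only in $0$, so their sum is closed. For the same reason $C(X)$ contains a positive definite matrix. The lemma follows by biduality.
\end{proof}

The next lemma is the Hermitian version of \cite[Corollary 2.3]{Ble}, which rests on the description of faces of spectrahedra in \cite{RG}.

\begin{lemma}\label{extreme}
Let $X$ be real, and let $\sigma$ span an extreme ray of $K(X)$ and have column space $R$. If $X$ meets $\PP R\times\PP\bar R$, then $\sigma\in C(X)$.
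\end{lemma}
\begin{proof}
Let $\tau\in L(X)$ be Hermitian with column space in $R$. Then $\sigma\pm\epsilon\tau\in K(X)$ for small $\epsilon>0$, so $\tau$ is a multiple of $\sigma$. Take a point $(z,w)$ of the intersection and put $x=zw^T$. Applying this to $x+x^*$ and $i(x-x^*)$ shows that $x$ is a complex multiple of $\sigma$. Hence $\sigma$ has rank one and represents a point of $X$.
\end{proof}

We call $X$ a \textit{graph over} $Y\subseteq\PP$ if $X=\{(y,\phi y) \mid y\in Y\}$ for a linear isomorphism $\phi$. Recall that an irreducible nondegenerate variety $Y\subseteq\PP$ of dimension $m$ has degree at least $n-m$, and has \textit{minimal degree} if equality holds. We also count $n$ linearly independent points as a variety of minimal degree, with $m=0$.

The homogeneous coordinate ring $S$ of a variety of minimal degree is Cohen--Macaulay \cite{EG},\cite{EH}. Its quotient by $m+1$ linear forms with no common zero on $Y$ therefore has dimension $n-m$, and so vanishes in degree $2$. For a graph over such a variety this gives
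\begin{equation}\label{mindim}
\dim L(X)=\dim S_2=\sum_{i=0}^m(n-i).
\end{equation}
We can now follow the argument used for real varieties in \cite{BSV}.

\begin{cor}\label{base}
If $X$ is real and is a graph over a variety $Y$ of minimal degree, then $K(X)=C(X)$.
\end{cor}
\begin{proof}
Let $\sigma=\sum c_a\,y_a\otimes\phi y_a$ span an extreme ray of $K(X)$, with $y_a\in Y$, $c_a\in\CC$ and column space $R$. The symmetric matrix $\sum c_a\,y_a\otimes y_a$ also has column space $R$, so the row space $\bar R$ of $\sigma$ equals $\phi R$. This symmetric matrix defines a nonzero functional on $S_2$, which annihilates $uS_1$ for every linear form $u$ vanishing on $R$.

If $\PP R$ did not meet $Y$, then $m+1$ general such forms would have no common zero on $Y$, and they would generate $S_2$. So there is a point $y\in Y\cap\PP R$, and Lemma \ref{extreme} applies to $(y,\phi y)$.
\end{proof}

\subsection{Faces and Boundary Points}
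The following two lemmas drive our inductions. For real symmetric matrices, compare the results on Carath\'eodory numbers and determinants in \cite{Hil16}.

\begin{lemma}\label{faces}
Suppose that $X$ is exact.
\begin{enumerate}
\item An element of $K(X)$ of rank $t$ is a sum of $t$ matrices $zz^*$ with $(z,\bar z)\in X$.
\item Let $R$ be the column space of a nonzero element of $K(X)$. Then $X'=X\cap(\PP R\times\PP\bar R)$ is exact and $L(X')=L(X)\cap(R\otimes\bar R)$.
\item If $X$ is finite, then it consists of $n$ points $(z_a,\bar z_a)$, where the $z_a$ form a basis.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\sigma=\sum z_az_a^*$, then each $z_a$ lies in the column space of $\sigma$. Subtracting the largest multiple of $z_1z_1^*$ that leaves a positive semidefinite matrix lowers the rank by one. This proves (1).

The space $L(X)\cap(R\otimes\bar R)$ is closed under adjoints and has an element that is positive definite on $R$. It is therefore spanned by its positive semidefinite elements. These lie in $C(X')$ by the first sentence of the proof, which gives (2).

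If $X$ is finite, then by (1) finitely many subspaces of dimension at most $n$ cover $K(X)$, so $\dim L(X)\le n$. Decomposing a positive definite element gives a basis $z_a$ such that the $z_az_a^*$ span $L(X)$. Up to scaling, their span contains no other rank one matrices.
\end{proof}

Let $\Delta(X)$ be the set of singular matrices in $L(X)$.

\begin{lemma}\label{boundary}
Let $X$ be irreducible and nondegenerate, with $n\ge2$. Then $\Delta(X)$ is an irreducible hypersurface in $L(X)$, and its general element has rank $n-1$. If $X$ is real and $K(X)$ contains a positive definite matrix, then every nonempty Zariski open subset of $\Delta(X)$ contains a dense subset of the boundary of $K(X)$.
\end{lemma}
\begin{proof}
For $t\le n$, a sum of $t$ general elements of the affine cone $\widehat X\subseteq L(X)$ has rank $t$. So $\Delta(X)$ is a hypersurface and contains matrices of rank $n-1$.

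Suppose that $\det=FG$ on $L(X)$. For $x\in\widehat X$ and nonsingular $\rho\in L(X)$, the polynomial $\det(\rho+sx)$ has degree at most one in $s$. Hence $F(\rho+sx)$ or $G(\rho+sx)$ does not depend on $s$. Since $L(X)\times\widehat X$ is irreducible, the same factor has this property for all $(\rho,x)$. That factor is constant, because $\widehat X$ spans $L(X)$.

In the real case the boundary of $K(X)$ lies in $\Delta(X)$ and has pure real dimension $\dim L(X)-1$. The Hermitian points of a proper subvariety of $\Delta(X)$ form a set of smaller real dimension.
\end{proof}

\section{Multidegrees and Linear Sections}

This section and the next use no real structure. We call $X\subseteq\PP\times\PP$ \textit{balanced} if it is irreducible and nondegenerate and $\delta_j=\delta_{m-j}$ for all $j$. The last condition is automatic when $X$ is real. We define $\delta$, $k$ and minimality for balanced varieties as before.

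The multidegrees of an irreducible variety form a log-concave sequence with no internal zeros. This is a form of the Khovanskii--Teissier inequalities, see \cite[Theorem 21]{Huh}. So for balanced $X$ we have $k\le m/2$, the nonzero terms among $\delta_0,\dots,\delta_k$ increase strictly, and $\delta_j=\delta$ for $k\le j\le m-k$.

Let $a$ be the least index with $\delta_a>0$. Both projections of $X$ have dimension $m-a$. Thus $X$ is the \textit{product} of its projections exactly when $a=m/2$. We dispose of this case first.

\begin{lemma}\label{product}
A balanced product $X=Y\times Y'$ satisfies \eqref{ineq}, with equality if and only if $X=\PP\times\PP$.
\end{lemma}
\begin{proof}
Here $k=m/2$ and $\delta=\deg Y\cdot\deg Y'\ge(n-k)^2$, while the right side of \eqref{ineq} is $n-k$. Equality means that $k=n-1$.
\end{proof}

For the rest of this section $X$ is balanced and is not a product. In particular $m\geq1$. Choose general linear forms $u_1,u_2,\dots$ in $z$ and $v_1,v_2,\dots$ in $w$, and put
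$$X_{ij}=X\cap\{u_1=\dots=u_i=v_1=\dots=v_j=0\}.$$
Let $\tX$ be the normalization of $X$ and let $\tX_{ij}\subseteq\tX$ be the subscheme defined by the same equations. Let $D$ and $D'$ be the pullbacks to $\tX$ of the two hyperplane classes. They are base point free, $D+D'$ is ample, and $\delta_j=D^{m-j}D'^{\,j}$.

We use Bertini's theorems in the following form \cite[\S3.4]{FOV}. A general member of a base point free linear system on a normal variety is normal, hence reduced. It is irreducible if the image of the associated map has dimension at least two. In particular $\tX_{ij}$ is the normalization of $X_{ij}$, and its multidegrees are $\delta_j,\dots,\delta_{m-i}$. The projections of a nonempty $X_{ij}$ therefore have dimensions $m-i-\max(a,j)$ and $m-j-\max(a,i)$. Cutting one hyperplane at a time we obtain:
\begin{equation}\label{irred}
X_{ij}\text{ is irreducible if } i+j<m \text{ and } i,j<m-a .
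\end{equation}
Since $a<m/2$, the second condition holds whenever $i,j\le m/2$.

All properties of sections that we consider are constructible, so they hold on a nonempty Zariski open set of choices of the $u_i$ and $v_j$. We also use the standard fact that a general hyperplane section of an irreducible nondegenerate variety of positive dimension spans the hyperplane.

\begin{lemma}\label{sections}
Let $0\le i,j\le k$. The linear forms in $z$ restrict to a subspace of dimension $n-i$ of $H^0(\tX_{ij},D)$, and
$$\dim H^0(\tX_{ij},D)\le\delta+m-k-i .$$
The symmetric statement holds for $w$ and $D'$.
\end{lemma}
\begin{proof}
We claim that for $j<k$ the restriction $H^0(\tX_{ij},D)\to H^0(\tX_{i,j+1},D)$ is injective. Otherwise $D-D'$ is effective on the irreducible variety $\tX_{ij}$. An effective divisor has nonnegative intersection with base point free classes. However, on $\tX_{ij}$ we have
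$$(D-D')\cdot D^{m-k-i}D'^{\,k-1-j}=\delta_{k-1}-\delta_k<0 .$$
This proves the claim, and so it is enough to treat $j=k$.

The variety $X_{0k}$ is irreducible of dimension $m-k$. Its first projection is generically finite, because $\delta_k>0$. The image is nondegenerate, by the claim with $i=0$. A general section of this image of codimension $i$ spans its linear space, which gives the first assertion.

For $i<m-k$ the variety $\tX_{ik}$ is irreducible by \eqref{irred}. So restricting sections of $D$ from $\tX_{ik}$ to $\tX_{i+1,k}$ has a one-dimensional kernel. After $m-k-i$ such restrictions we reach $\delta$ reduced points, which gives the second assertion.
\end{proof}

Comparing the two assertions, we get:

\begin{cor}\label{complete}
The variety $X$ satisfies \eqref{ineq}. If $X$ is minimal and $i,j\le k$, then every section of $D$ or of $D'$ on $\tX_{ij}$ is the restriction of a linear form.
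\end{cor}

\section{Structure of Minimal Varieties}

We continue to assume that $X$ is balanced and is not a product. All multidegrees of a graph are equal, so a graph has $k=0$. Graphs can be recognized from one hyperplane section.

\begin{lemma}\label{graph}
If $X$ is not a graph, then no nonzero linear form in $w$ vanishes on $X_{10}$.
\end{lemma}
\begin{proof}
Suppose that for general $u_1$ some $v\ne0$ vanishes on $X_{10}$. Then $v/u_1$ is a nonzero section of $D'-D$ on $\tX$. By the symmetry of the multidegrees,
$$(D'-D)\cdot(D+D')^{m-1}=0.$$
Since $D+D'$ is ample, this section has no zeros. It identifies the line bundles $D$ and $D'$, and such an identification is unique up to a scalar. Under it a general linear form in $z$ is a linear form in $w$. So the two $n$-dimensional spaces of linear forms coincide, and $X$ is a graph.
\end{proof}

\begin{lemma}\label{flat}
Suppose that $k=0$. If $X$ is not a graph, then $\delta>n-m$ and
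\begin{equation}\label{large}
\dim L(X)\ \ge\ 2n+\sum_{i=0}^{m-2}(n-1-i).
\end{equation}
In particular, a minimal $X$ with $k=0$ is a graph over a variety of minimal degree.
\end{lemma}
\begin{proof}
Let $b_i$ be the dimension of the space of linear forms in $w$ restricted to $X_{i0}$. We have $b_0=b_1=n$ by Lemma \ref{graph}. For $i<m$ the variety $\tX_{i0}$ is irreducible and all of its multidegrees are equal. As in the previous proof, a nonzero section of $D'-D$ on it has no zeros. These sections therefore form a space of dimension at most one, and so $b_{i+1}\ge b_i-1$. Hence
$$b_i\ge n-i+1\qquad\text{for } 1\le i\le m.$$
The set $X_{m0}$ consists of $\delta$ points, so $\delta\ge b_m>n-m$.

For $0\le i\le m$ the bilinear forms $u_{i+1}v$ span a space of dimension $b_i$ on $X_{i0}$, and they vanish on $X_{i+1,0}$. Therefore $\dim L(X)\ge b_0+\dots+b_m$, which gives \eqref{large}.
\end{proof}

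Next we show that minimality passes to sections when $k\ge1$. Let $H$ and $H'$ be the hyperplanes of $\CC^n$ defined by $u_1$ and $v_1$.

\begin{lemma}\label{descent}
Suppose that $X$ is minimal and $k\ge1$. Then
$$L(X_{11})=L(X)\cap(H\otimes H').$$
If $m\ge3$, then $X_{11}\subseteq\PP H\times\PP H'$ is balanced and minimal. If $m=2$, it is a graph over $n-1$ independent points.
\end{lemma}
\begin{proof}
Let $b$ be a bilinear form vanishing on $X_{11}$. On $\tX_{10}$ the quotient $b/v_1$ is a section of $D$. By Corollary \ref{complete} it is a linear form $u$. Then $(b-uv_1)/u_1$ is a section of $D'$ on $\tX$, so it is a linear form $v$. Thus $b=uv_1+u_1v$ on $X$, and $b$ annihilates $L(X)\cap(H\otimes H')$. This proves the equality.

By Lemma \ref{sections} the section $X_{11}$ is nondegenerate in $\PP H\times\PP H'$. If $m=2$, it has $\delta=n-1$ points, so both of its projections are bases. If $m\ge3$, it is irreducible with multidegrees $\delta_1,\dots,\delta_{m-1}$. Its invariants are $n-1$, $m-2$, $k-1$ and $\delta$, so equality in \eqref{ineq} persists.
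\end{proof}

Finally we identify the pairs of hyperplanes that arise from singular matrices in $L(X)$.

\begin{lemma}\label{dominant}
Consider the map that sends a matrix of rank $n-1$ in $\Delta(X)$ to its column space and its row space.
\begin{enumerate}
\item If $X$ is a graph with isomorphism $\phi$, then the image is a Zariski dense subset of the set of pairs $(H,\phi H)$.
\item If $X$ is not a graph and $m\ge2$, then the image is Zariski dense in the set of all pairs of hyperplanes.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (1) every element of $L(X)$ becomes symmetric when the factors are identified by $\phi$. A general hyperplane is spanned by $n-1$ points $y_a$ of the first projection, and it is the column space of $\sum y_a\otimes\phi y_a$.

In case (2) fix a general $H$. The section $X_{10}$ is irreducible and its first projection spans $H$. Its second projection is nondegenerate by Lemma \ref{graph}, so a general hyperplane is spanned by points of that projection. Take $n-1$ general points $(z_a,w_a)$ of $X_{10}$. Then the $z_a$ span $H$ and the $w_a$ span a general hyperplane. These are the column space and the row space of $\sum z_aw_a^T$.
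\end{proof}

\section{Proofs of Main Theorems}\label{proofs}

\begin{prop}\label{sufficient}
Let $X$ be real, balanced and minimal, and suppose that $K(X)$ contains a positive definite matrix. Then $X$ is exact.
\end{prop}
\begin{proof}
We use induction on $m$. If $X$ is a product, then $X=\PP\times\PP$ by Lemma \ref{product}, and the claim is the spectral theorem. If $X$ is not a product and $k=0$, we apply Lemma \ref{flat} and Corollary \ref{base}.

In the remaining case $k\ge1$, so $m\ge2$ and $X$ is not a graph. By Lemmas \ref{boundary} and \ref{dominant}(2), a dense set of boundary points $\sigma$ of $K(X)$ have as column space a hyperplane $H$ such that Lemma \ref{descent} applies to the pair $(H,\bar H)$. For such $\sigma$ the section $X'=X\cap(\PP H\times\PP\bar H)$ is real. Moreover $\sigma$ lies in $L(X')$ and is positive definite on $H$.

We have $K(X')=C(X')$, by Corollary \ref{base} if $m=2$ and by induction if $m\ge3$. Hence $\sigma\in C(X)$. Since $C(X)$ is closed, it contains the whole boundary of $K(X)$. A closed pointed convex cone of dimension at least two is the convex hull of its boundary, so $K(X)=C(X)$.
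\end{proof}

\begin{prop}\label{necessary}
Let $X$ be real, balanced and exact. Then $X$ is minimal.
\end{prop}
\begin{proof}
We again use induction on $m$. If $X$ is a product, then $L(X)$ consists of all matrices. Exactness then forces $X$ to contain all points $(z,\bar z)$, so $X=\PP\times\PP$. Assume from now on that $X$ is not a product.

Suppose that $X$ is a graph over $Y$. By Lemmas \ref{boundary} and \ref{dominant}(1), some element of $K(X)$ has as column space a hyperplane $H$ that is general for $Y$, and $\bar H=\phi H$. By Lemma \ref{faces}(2) the graph over $Y\cap\PP H$ is exact. If $m=1$, then Lemma \ref{faces}(3) gives $\deg Y=n-1$. If $m\ge2$, then induction gives $\deg Y=(n-1)-(m-1)$. In both cases $X$ is minimal.

Suppose next that $X$ is not a graph and $m=1$. Then $k=0$, and \eqref{large} gives $\dim L(X)\ge2n$. By Lemma \ref{faces}(1), each boundary point of $K(X)$ is a sum of at most $n-1$ matrices $zz^*$ with $(z,\bar z)\in X$. These matrices form a semialgebraic set of dimension at most two. Hence $\dim L(X)-1\le2(n-1)$, which is a contradiction.

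Finally, suppose that $X$ is not a graph and $m\ge2$. By Lemmas \ref{boundary} and \ref{dominant}(2), some element of $K(X)$ has column space $H$ such that $X'=X\cap(\PP H\times\PP\bar H)$ is a general section $X_{11}$. By Lemma \ref{faces}(2) this section is exact, and in particular nondegenerate. If $m=2$, then Lemma \ref{faces}(3) shows that $\delta=n-1$ and that $X'$ is a graph over independent points. If $m\ge3$, then $X'$ is balanced, and it is minimal by induction. When $k\ge1$, both cases give
$$\delta=(n-1)-(m-2)+(k-1)=n-m+k,$$
as required.

It remains to exclude $k=0$. In that case $X'$ is a graph over a variety of minimal degree and dimension $m-2$ in $\PP H$. For $m\geq 3$ this follows from Lemma \ref{flat}. By Lemma \ref{faces}(2) the space $L(X')$ has codimension at most $2n-1$ in $L(X)$. So \eqref{mindim} gives
$$\dim L(X)\le 2n-1+\sum_{i=0}^{m-2}(n-1-i),$$
which contradicts \eqref{large}.
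\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{dual}]
In Theorem \ref{main} the complexification of $Z$ is real and balanced. Inequality \eqref{ineq} follows from Lemma \ref{product} and Corollary \ref{complete}. The case of equality follows from Lemma \ref{duality} and Propositions \ref{sufficient} and \ref{necessary}.

In Theorem \ref{dual} the cone spans $L$, so either condition implies that $L$ is spanned by its rank one elements. Then $Z$ lies in no hyperplane and the cone is $K(X)$. Its extreme rays all have rank one if and only if $X$ is exact, and the two propositions apply again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{shape}]
The claim is clear for $X=\PP\times\PP$, so assume that $X$ is not a product. Let $j\le k$ and $\delta_j>0$. By Lemma \ref{sections} the first projection maps $X_{0j}$ generically finitely onto an irreducible nondegenerate variety $Y_j$ of dimension $m-j$. Since the nonzero multidegrees increase strictly up to $\delta_k$, we get
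$$n-m+j\ \le\ \deg Y_j\ \le\ \delta_j\ \le\ \delta-(k-j)\ =\ n-m+j .$$
For the least such $j$ the variety $Y_j$ is the whole first projection of $X$, which is the Zariski closure of $Z$ in $\PP$.
\end{proof}

\section{Trigonometric Polynomials}\label{trig}

Let $\Lambda\subset\ZZ^d$ have $n$ elements and suppose that $\Lambda-\Lambda$ generates $\ZZ^d$. Let $Q$ be the convex hull of $\Lambda$, and let $Z$ be the image of the torus $|\zeta_1|=\dots=|\zeta_d|=1$ under $\zeta\mapsto(\zeta^\lambda)_{\lambda\in\Lambda}$. Hermitian forms on $Z$ are exactly the real trigonometric polynomials with frequencies in $\Lambda-\Lambda$.

The complexification $X$ is the closure of the set of points $((t^\lambda),(t^{-\lambda}))$ with $t\in(\CC^*)^d$. At any other point $(z,w)$ of $X$, the vectors $z$ and $w$ are supported on opposite proper faces of $Q$, so $w\ne\bar z$. Hence $Z$ is an irreducible real variety of dimension $d$. By Theorem \ref{main}, the set $\Lambda$ has the extension property if and only if $Z$ is minimal.

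By Bernstein's theorem \cite{Ber}, $\delta_j$ is the normalized mixed volume of $d-j$ copies of $Q$ and $j$ copies of $-Q$. Write $\Vol$ for normalized lattice volume. For a facet $F$ of $Q$, let $\omega_F$ be the width of $Q$ with respect to the primitive normal vector of $F$. The facet formula for mixed volumes gives
\begin{equation}\label{width}
\delta_0=\Vol Q,\qquad \delta_0+\delta_1=\sum_F\omega_F\Vol F .
\end{equation}

We need a theorem of Batyrev and Nill \cite{BaN}. A lattice polytope of dimension $d$ satisfies $\Vol Q\ge|Q\cap\ZZ^d|-d$. Up to an affine automorphism of the lattice, equality holds only in two cases. Either $d\geq 2$ and $Q$ is a certain simplex of normalized volume $4$, or $Q$ is a \textit{Lawrence prism}. The latter is the convex hull of the segments $\{e_i\}\times[0,a_i]$, where $e_1,\dots,e_d$ are the vertices of a unimodular simplex in $\ZZ^{d-1}$ and the $a_i$ are nonnegative integers.

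\begin{proof}[Proof of Corollary \ref{FR}]
For $d=1$ we have $k=0$, and minimality says that $Q$ has length $n-1$. This is case (1).

Let $d\ge2$ and suppose that $Z$ is minimal. By Corollary \ref{shape} we have $\delta_0=n-d$ and $\delta_1-\delta_0\le1$. So $\Lambda=Q\cap\ZZ^d$, and $Q$ is one of the polytopes above. For a simplex, \eqref{width} gives $\delta_1=d\,\delta_0$, which excludes the simplex of volume $4$.

For a Lawrence prism put $A=\sum a_i=\delta_0$ and $M=\max a_i\ge1$. The top and bottom facets have volume $1$ and width $M$. The side opposite to $e_i$ has volume $A-a_i$ and width $1$. Now \eqref{width} gives
$$\delta_1-\delta_0=(d-3)A+2M .$$
For $d\ge3$ this is at least $2$, which is impossible. For $d=2$ it equals $|a_1-a_2|$, and we obtain case (2).

Conversely, in case (2) the multidegrees are $(n-2,n-2,n-2)$ or $(n-2,n-1,n-2)$. Both give equality in \eqref{ineq}.
\end{proof}

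\section{Quadrics, Spheres and Products}\label{examples}

Each of the remaining examples from the introduction reduces to a computation of intersection numbers.

Suppose that $X$ is an irreducible nondegenerate complete intersection of two bilinear equations, with $n\ge3$. Its nonzero multidegrees are $1,2,1$, and $m=2n-4$, $k=n-2$. So $X$ is minimal, in agreement with the complex S-lemma. For three equations and $n\ge4$ the nonzero multidegrees are $1,3,3,1$, while $n-m+k=2$.

Embed $\CC\PP^1$ by the polynomials of bidegree $(a,b)$ in $(\zeta,\bar\zeta)$, where $a\ge b\geq 0$ and $a\geq1$. The Hermitian forms are the polynomials of degree at most $a+b$ on the sphere. We have $n=(a+1)(b+1)$, and the multidegrees are $(2ab,\,a^2+b^2,\,2ab)$. For $a=b$, equality in \eqref{ineq} means that $a=1$. For $a>b$ it means that
$$(a-b)^2+(a-1)^2+(b-1)^2=2,$$
so $(a,b)$ is $(1,0)$ or $(2,1)$. The last case is the representation of cubics on the sphere \cite{Hil22}, and we see that it has no analogue in higher degree.

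The Segre embedding of $\RR\PP^2\times\CC\PP^1$ has $n=6$, $m=4$ and multidegrees $(0,3,4,3,0)$. It is minimal, which is the consequence of \cite{Wor} mentioned earlier.

Finally, embed $\RR\PP^1\times\CC\PP^{r-1}$ by $(t,v)\mapsto(v,tv,\dots,t^dv)$, so that $n=r(d+1)$. The complexification is $\CC\PP^1\times\CC\PP^{r-1}\times\CC\PP^{r-1}$. If $h,\alpha,\beta$ are the hyperplane classes of the factors, then $D=dh+\alpha$ and $D'=dh+\beta$. The nonzero multidegrees are $\delta_{r-1}=\delta_r=rd$, and $m=2r-1$, so equality holds in \eqref{ineq}. This is the matrix Fej\'er--Riesz theorem in its sum of squares form.

\begin{proof}[Proof of Corollary \ref{Slemma}]
Let $Z$ be the subset of the last example defined by $v^*Jv=0$. It is an irreducible real variety of dimension $m=2r-2$ that lies in no hyperplane. A Hermitian form in $v$ that vanishes whenever $v^*Jv=0$ is a multiple of $v^*Jv$. Together with the last example, this shows that $\lambda$ exists if and only if $v^*A(t)v$ agrees on $Z$ with a sum of Hermitian squares. So we must decide when $Z$ is minimal.

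The multidegree $\delta_j$ is the coefficient of $h\alpha^{r-1}\beta^{r-1}$ in $(dh+\alpha)^{m-j}(dh+\beta)^j(\alpha+\beta)$. The nonzero ones are
$$\delta_{r-2}=rd,\qquad\delta_{r-1}=2(r-1)d,\qquad\delta_r=rd .$$
For $r=2$ we have $k=0$ and $\delta=2d=n-m$. For $r\ge3$ we have $k=r-1$, and minimality reads $2(r-1)d=rd+1$. This holds only for $(r,d)=(3,1)$.
\end{proof}

Our argument works in the dual cone and does not find the least number of squares. One square suffices in the Fej\'er--Riesz theorem, and $r$ squares suffice in its matrix version. On a real variety of minimal degree $m+1$ real squares suffice \cite{BPSV}, and they can be combined in pairs into Hermitian squares. We expect the same count in general.

\begin{conj}
On a minimal irreducible real variety of dimension $m$, every nonnegative Hermitian form is a sum of $\lfloor m/2\rfloor+1$ Hermitian squares.
\end{conj}

\end{document}
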